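\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cO}{{\mathcal O}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Twisted doubles]{Twisted doubles and symplectic 6-manifolds with prescribed rational cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed simply connected 6-manifold with $b_2\geq 2$ has the rational homotopy type of a symplectic manifold if and only if it has a degree two class with non-zero cube. The cup product and the third Betti number are prescribed together, with no stabilization. The examples are doubles of blown-up algebraic threefolds, glued by a symplectomorphism of a hypersurface.
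\end{abstract}

\section{Introduction}

This article is about the cohomology rings of closed symplectic 6-manifolds. Such a ring satisfies Poincar\'e duality and contains a degree two class with non-zero cube. We show that for simply connected manifolds with $b_2\geq2$ there is no other restriction over $\QQ$.

\begin{thm}\label{main}
Let $A$ be a finite dimensional graded commutative $\QQ$-algebra satisfying Poincar\'e duality in dimension $6$, with $A^1=0$ and $\dim A^2\geq 2$. Let $c\in A^2$ satisfy $c^3\neq0$. Then there are infinitely many pairwise deformation inequivalent closed simply connected symplectic $6$-manifolds $X$ with $H^*(X;\QQ)\cong A$. The isomorphism takes the canonical class to a positive multiple of $c$, and the symplectic class can be taken arbitrarily close to $c$.
\end{thm}

Closed simply connected 6-manifolds are formal \cite{NM}, so their rational homotopy types are determined by their cohomology rings.

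\begin{cor}
A closed simply connected $6$-manifold with $b_2\geq2$ is rationally homotopy equivalent to a closed symplectic $6$-manifold if and only if it has a degree two class with non-zero cube.
\end{cor}

This applies, for example, to $\CP^3\#\CP^3$, to $\CP^3\#(S^2\times S^4)$, and to $Z\times S^2$ for every closed simply connected 4-manifold $Z$ with $b_2(Z)>0$, including those with definite intersection form.

\medskip

Thurston \cite{Th} conjectured that a closed almost complex manifold is symplectic as soon as it has a degree two class with non-zero top power. This is false in dimension 4 by the work of Taubes \cite{Ta}, and open in higher dimensions. Its algebraic version asks which Poincar\'e duality algebras, or rational homotopy types, belong to closed symplectic manifolds; see \cite{LO,TO}. Theorem \ref{main} answers that version for simply connected 6-manifolds with $b_2\geq 2$. It does not treat $b_2=1$, where the ring is determined by $b_3$ alone, and it does not prescribe integral invariants.

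Earlier constructions in dimension 6 control other invariants. Gompf \cite{Gompf} realized all finitely presented fundamental groups, and Halic \cite{Ha} all possible Chern numbers. Among manifolds with $c_1=0$, Smith, Thomas and Yau \cite{STY} studied conifold transitions, and Fine and Panov \cite{FP} realized all fundamental groups. Baldridge and Kirk \cite{BK} used coisotropic Luttinger surgery to obtain infinite families with bounded Betti numbers, and Akhmedov \cite{Ak} obtained simply connected examples by twisted sums along 4-tori. Donaldson's hypersurfaces \cite{Do} inherit $H^2$ from the ambient manifold, but have very large $b_3$. As far as we know, no earlier construction prescribes both the cubic form on $H^2$ and $b_3$.

\medskip

As in \cite{BK,Ak}, we cut along a submanifold of codimension two and reglue with a twist. In place of a torus we use a surface of general type whose symplectomorphisms act on cohomology through an arithmetic group. We first build a manifold with very large $b_2$ whose cubic form contains the desired one. We then glue two copies of it by a map which fixes the desired subspace and puts everything else in general position. The unwanted part of $H^2$ cancels the unwanted part of $H^3$.

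Gluing two blown-up threefolds along a divisor comes from the smoothing theory of Kawamata and Namikawa \cite{KN}. Controlling the result through the relative position of two lattices is familiar from twisted connected sums \cite{CHNP}, and Hashimoto and Sano \cite{HS} combined blow-ups along many curves with a twisted gluing to produce non-K\"ahler complex threefolds. Our use of circle actions goes back to McDuff \cite{Mc2}, and the monodromy theorem we need is due to Ebeling \cite{E1,E2}.

\section{Twisted doubles}

We use the same letter for a submanifold, its homology class and its Poincar\'e dual. A hypersurface means a closed connected symplectic submanifold of real codimension two. The following form of inflation is standard.

\begin{lem}\label{neck}
Let $D$ be a hypersurface in a closed symplectic $6$-manifold $(Y,\omega)$, and put $\omega_D=\omega|_D$ and $N=D|_D$. Let $\sigma$ be a closed $2$-form on $D$ with $[\sigma]=[\omega_D]+TN$ for some $T>0$. If the segment from $\omega_D$ to $\sigma$ consists of symplectic forms, then $Y$ has a symplectic form in the class $[\omega]+TD$ which restricts to $\sigma$ on $D$.
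\end{lem}

\begin{proof}
On the unit normal bundle $\Pi$ of $D$ choose a connection form $\alpha$ with $d\alpha=(\sigma-\omega_D)/T$. The form $\omega_D+d(z\alpha)$ is symplectic on $\Pi\times[0,T]$. Collapsing the circles at both ends gives a symplectic $S^2$-bundle over $D$ with fibers of area $T$. It has two sections, carrying the forms $\omega_D$ and $\sigma$, with normal classes $-N$ and $N$. Take its symplectic sum \cite{Gompf} with $Y$ along the first section. The result is diffeomorphic to $Y$, with the second section corresponding to $D$, and its form has the stated class.
\end{proof}

For the rest of this section, $(Y,\omega)$ is a closed simply connected symplectic 6-manifold with $b_3(Y)=0$ and $[\omega]$ rational, and $D\subset Y$ is a simply connected hypersurface. Put
$$V=H^2(D;\QQ),\qquad r=\dim V,\qquad N=D|_D.$$
We assume that the restriction $H^2(Y;\QQ)\to V$ is injective, and denote its image by $\cN$.

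Let $C_1,\dots,C_q$, $q\geq1$, be oriented embedded spheres in $D$ whose classes are linearly independent modulo $\cN$. Each is assumed to be either symplectic, with its symplectic orientation, or Lagrangian. They may intersect one another arbitrarily.

We will blow up these spheres in order, perturbing the form at each stage so that the next sphere is symplectic. The proper transform of $D$ is always identified with $D$. The resulting manifold $\hat Y$ is simply connected, has $b_3=0$, and has second cohomology
$$\hat H=H^2(Y;\QQ)\oplus\QQ E_1\oplus\cdots\oplus\QQ E_q,$$
where $E_i$ is the pullback of the $i$th exceptional class. The class $E_i$ restricts to $C_i$ on $D$. Hence $\hat H\to V$ is injective; denote its image by $\hat\cN$. The normal class of $D$ in $\hat Y$ is
$$\nu=N-\textstyle\sum_i C_i\in\hat\cN .$$
For a single blow-up along a curve $C$ with normal bundle of degree $e$ one has $(u-tE)^3=u^3-3t^2\,u\cdot C+et^3$. By induction,
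\begin{equation}\label{cubic}
\Big(u-\sum_i t_iE_i\Big)^3=u^3-3\sum_i t_i^2\,u\cdot C_i+R(t),
\end{equation}
where
$$R(t)=\sum_i (C_i^2+N\cdot C_i)\,t_i^3+\sum_{j<i}(C_i\cdot C_j)(3t_i^2t_j-t_i^3).$$
Note that $R$ does not depend on $u$.

\begin{prop}\label{double}
Let $W\subset\hat H$ be a subspace containing $[\omega]$, and let $g$ be a symplectomorphism of $(D,\omega_D)$. Assume:
\begin{enumerate}
\item[(a)] $g^*$ fixes $W|_D$ pointwise, $g^*\nu=-\nu\neq0$, and $\hat\cN\cap g^*\hat\cN=W|_D\oplus\QQ\nu$;
\item[(b)] $W$ contains a class $w=u-\sum t_iE_i$ with $t_1>\cdots>t_q>0$ such that, whenever $C_i$ is Lagrangian,
\begin{equation}\label{area}
\Big(u|_D-t_iN-\sum_{j<i}(t_j-t_i)C_j\Big)\cdot C_i>0 .
\end{equation}
\end{enumerate}
Then for all small $\epsilon>0$ there is a closed simply connected symplectic $6$-manifold $X$ with $H^2(X;\QQ)\cong W$, whose cubic form is twice that of $W$ and whose symplectic class is $[\omega]+\epsilon w$. Moreover
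$$b_3(X)=2\big(r+\dim W+1-2\dim\hat H\big).$$
If $K_Y+D=\kappa[\omega]$, then $K_X$ corresponds to $\kappa[\omega]$.
\end{prop}

\begin{proof}
Choose a convex $C^0$-neighborhood $\cU$ of $\omega_D$ in the closed 2-forms on $D$, so small that the convex hull of $\cU\cup g^*\cU$ consists of symplectic forms. Put $t_{q+1}=0$. For $1\leq i\leq q+1$ choose a closed form $\beta_i$ on $D$ in the class
$$u|_D-t_iN-\sum_{j<i}(t_j-t_i)C_j .$$
If $C_i$ is Lagrangian, (\ref{area}) allows us to choose $\beta_i$ so that it restricts to a positive area form on $C_i$. For small $\epsilon$, all the forms $\sigma_i=\omega_D+\epsilon\beta_i$ lie in $\cU$, and $C_i$ is $\sigma_i$-symplectic for each $i\leq q$.

Let $Y_i$ denote the manifold after $i$ blow-ups, and let $D_i=D-\sum_{j\leq i}E_j$ be the class of the proper transform. We claim that $Y_{i-1}$ has a symplectic form which restricts to $\sigma_i$ on $D$ and lies in the class
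$$a_i=[\omega]+\epsilon\Big(u-t_iD-\sum_{j<i}(t_j-t_i)E_j\Big).$$
For $i=1$ a small perturbation of $\omega$ has these properties.

Given such a form on $Y_{i-1}$, add $\eta$ times a fixed closed form dual to $D_{i-1}$, and blow up $C_i$ with size $\eta$ \cite{Mc1}, using a normal form in which $D$ is linear. This is possible for all small $\eta>0$, because the admissible size of a blow-up is uniform over compact families of forms. The new class is
$$a_i+\eta D_{i-1}-\eta E_i=a_i+\eta D_i .$$
The new form on the proper transform tends to $\sigma_i$ as $\eta\to0$, so it lies in $\cU$ for small $\eta$. Since $a_{i+1}=a_i+\epsilon(t_i-t_{i+1})D_i$, Lemma \ref{neck} with $T=\epsilon(t_i-t_{i+1})-\eta$ completes the induction.

Thus $\hat Y=Y_q$ has a symplectic form in the class $[\omega]+\epsilon w$ which restricts to $\sigma_{q+1}$. By (a), the forms $\sigma_{q+1}$ and $g^*\sigma_{q+1}$ are cohomologous. The segment joining them is symplectic, so Moser's theorem isotopes $g$ to a symplectomorphism of $(D,\sigma_{q+1})$. It reverses the normal class. Let $X$ be the symplectic sum of two copies of $\hat Y$ along $D$ by this map. We call $X$ the \emph{twisted double}.

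A fiber of the last exceptional divisor is a sphere meeting $D$ transversely once. Hence $\hat Y\setminus D$ is simply connected, and so is $X$.

Collapsing the circles in the gluing region maps $X$ onto $X_0=\hat Y\cup_g\hat Y$. Since $H^1(D)=0$, the Mayer--Vietoris sequence gives
$$H^2(X_0;\QQ)=\{(x,x')\in\hat H\oplus\hat H:\ x|_D=g^*(x'|_D)\}\cong\hat\cN\cap g^*\hat\cN .$$
The Leray sequence of the collapsing map gives an exact sequence
$$H^0(D;\QQ)\to H^2(X_0;\QQ)\to H^2(X;\QQ)\to H^1(D;\QQ)=0,$$
in which the first map has image spanned by $(D_q,-D_q)$. This class corresponds to $\nu$. By (a), the map $x\mapsto(x,x)$ therefore identifies $W$ with $H^2(X;\QQ)$. The fundamental class of $X$ maps to the sum of the two fundamental classes, so the cube of $(x,x)$ is $2x^3$.

The symplectic class of the sum is induced by the two symplectic classes. Its canonical class is induced by the two copies of $K_{\hat Y}+D_q$, which is the pullback of $K_Y+D$. Finally
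$$\chi(X)=2\chi(\hat Y)-2\chi(D)=4\dim\hat H-2r,$$
and this determines $b_3(X)$.
\end{proof}

\section{Producing symplectic 6-manifolds with a given cohomology ring}

Fix $A$ and $c$ as in Theorem \ref{main}, and write $n=\dim A^2$ and $2b=\dim A^3$. By Poincar\'e duality, $A$ is determined by $b$ together with the cubic form on $A^2$, taken up to a non-zero scalar.

Let $d$ be a large odd integer, let $m\in\{d-1,d\}$, and put $M=m+d-2$. Let $B\subset\CP^3$ be the Fermat surface $x_0^d+x_1^d+x_2^d+x_3^d=0$, and set
$$Y=B\times\CP^1 .$$
Let $H$ and $F$ be the hyperplane classes of the two factors. Let $\omega$ be the sum of the Fubini--Study forms, so that $[\omega]=H+F$ and $[\omega]^3=3d$. Let $D\subset Y$ be a smooth divisor of bidegree $(m,M)$. The bidegree is chosen so that
\begin{equation}\label{adjoint}
K_Y+D=(M-2)[\omega].
\end{equation}

By the Lefschetz theorem, $D$ is simply connected and $H^2(Y;\ZZ)$ is a primitive sublattice of $V_\ZZ=H^2(D;\ZZ)$. So the pair $(Y,D)$ satisfies the assumptions of the previous section. Put $h=[\omega_D]$. By Moser's theorem, a path of smooth divisors induces a symplectomorphism between its endpoints. We use this to transport spheres from special smooth divisors to $D$.

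Our main result is the following. It implies Theorem \ref{main}, since the values of $K^3$ are unbounded.

\begin{thm}\label{result}
For every sufficiently large odd $d$ there is a choice of $m$ and a twisted double $X$ of $(Y,D)$ with $H^*(X;\QQ)\cong A$. Under this isomorphism $K_X=(M-2)c$, and the symplectic class can be taken arbitrarily close to $c$. Moreover $K_X^3=6d(M-2)^3$.
\end{thm}

We prove this by finding the data required in Proposition \ref{double}. The spheres and symplectomorphisms come from Lemma \ref{lines} and Proposition \ref{monodromy}. The rest is lattice theory and linear algebra, carried out in Lemmas \ref{classes}, \ref{subspace} and \ref{twist}.

\bigskip

We start with the size of $V$. Adjunction gives
\begin{align*}
\chi(D)&=c_2(Y)\cdot D+K_Y\cdot D^2+D^3=(2+4+6)d^4+O(d^3),\\
K_D^2&=(M-2)^2\,d\,(M+2m)=16d^4+O(d^3).
\end{align*}
Since the signature is $(K_D^2-2\chi(D))/3$, we obtain
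\begin{equation}\label{size}
r=12d^4+O(d^3),\qquad b^+(D)=\tfrac{14}{3}d^4+O(d^3).
\end{equation}
Also $r\equiv K_D^2\equiv M \pmod 2$. We can therefore choose $m$ so that $r+n+1-b$ is even, and we do so. Define
$$s=h\cdot N=d(m^2+2mM),\qquad k=\tfrac12(r+n+1-b)-b_2(Y)-s .$$
Then $s\leq 5d^3$, $b_2(Y)\leq d^3$ and $k=6d^4+O(d^3)$. We will use $s$ symplectic spheres and $k$ Lagrangian spheres. With $q=s+k$ and $\dim W=n$, Proposition \ref{double} then gives $b_3(X)=2b$.

\begin{lem}\label{planes}
Let $d$ be large, and let $V_0\subset V$ be a subspace of dimension at most $7d^3$ containing $\cN$. Then $V_\ZZ\cap V_0^\perp$ contains an orthogonal sum of $4d^4$ hyperbolic planes.
\end{lem}

\begin{proof}
Enlarge $V_0$ to a nondegenerate subspace of dimension at most $14d^3$. Its orthogonal complement in $V_\ZZ$ is even, because it is orthogonal to $K_D$. Since $V_\ZZ$ is unimodular, the discriminant group of the complement has at most $14d^3$ generators. By \cite[Corollary 1.13.5]{Ni}, an indefinite even lattice splits off a hyperbolic plane if its rank exceeds the number of generators of its discriminant group by at least $3$. By (\ref{size}) this can be applied $4d^4$ times.
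\end{proof}

\begin{lem}\label{lines}
There are symplectic spheres $e_1,\dots,e_s\subset D$ of area $1$ with $N=\sum e_j$ in $V_\ZZ$.
\end{lem}

\begin{proof}
Since $N=(mH+MF)|_D$, it suffices to write each of $F|_D$ and $H|_D$ as a sum of such spheres. We may use a different smooth divisor for each. Let $\pi_1,\dots,\pi_d$ be the linear factors of $x_0^d+x_1^d$. Each plane $\pi_i=0$ cuts $B$ in $d$ lines through a point, and these $d^2$ lines are distinct. Let $y_0,y_1$ be coordinates on $\CP^1$.

Consider first the divisor
$$\pi_1\cdots\pi_m\,y_1^M+y_0\gamma(x,y)=0,$$
with $\gamma$ general. By Bertini's theorem it can only be singular on the fiber $y_0=0$, at a singular point of the reduced curve $\pi_1\cdots\pi_m=0$. At these finitely many points $\gamma\neq0$, so the divisor is smooth. Its fiber $y_0=0$ is a union of $md$ lines and represents $F$.

Consider next
$$\alpha(x)\beta(y)+\pi_1\gamma(x,y)=0,$$
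with $\alpha,\beta,\gamma$ general. The base locus is $\pi_1=\alpha\beta=0$. Where just one of $\alpha,\beta$ vanishes, $d(\alpha\beta)$ is not a multiple of $d\pi_1$. At the finitely many points where both vanish, $\gamma\,d\pi_1\neq0$. So this divisor is also smooth. Its section $\pi_1=0$ represents $H$, and is a reduced union of curves of the form $(\text{line})\times\{\text{pt}\}$ and $\{\text{pt}\}\times\CP^1$.
\end{proof}

The algebraic monodromy of $D$ preserves the large subspace $\cN$. The next lemma provides a Dehn twist which does not, and this is the key point of the construction.

\begin{lem}\label{antidiagonal}
Let $\ell\subset B$ be a line. Then $D$ contains a Lagrangian sphere $S$ whose class in $H_2(Y)$ is $[\ell]-[\CP^1]$. The class of $S$ in $V$ does not lie in $\cN$.
\end{lem}

\begin{proof}
After a unitary change of coordinates, $\ell=\{x_2=x_3=0\}$ and $B$ has equation $x_2G_2+x_3G_3=0$. As $B$ is smooth, $G_2$ and $G_3$ restrict to coprime forms of degree $d-1$ on $\ell$. Two such forms generate all binary forms of degree at least $2d-3$, and $M\geq2d-3$. So there are $\phi_2,\phi_3$ of bidegree $(m-1,M)$ with
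$$\phi_2G_2+\phi_3G_3=(x_0y_0+x_1y_1)^M\quad\text{on }\ell\times\CP^1 .$$
Put $\tau=x_2\phi_3-x_3\phi_2$, which has bidegree $(m,M)$. Near each point of $\ell$ in $B$ we have $x_2=zG_3$ and $x_3=-zG_2$, where $z$ is a local equation of $\ell$. Therefore
$$\tau=z\,(\phi_2G_2+\phi_3G_3).$$
The second factor has no zero on the sphere
$$S_0=\{([x_0:x_1],[\bar x_0:\bar x_1])\}\subset\ell\times\CP^1 .$$
So near $S_0$ the divisor $\tau=0$ is smooth and equal to $\ell\times\CP^1$, in which $S_0$ is Lagrangian.

A nearby smooth divisor contains a $C^\infty$-small deformation of a neighborhood of $S_0$. The form $\omega$ is exact on this neighborhood. By Moser's argument the smooth divisor contains a Lagrangian sphere $S$ close to $S_0$, and $S$ has the stated class.

If $S$ lay in $\cN$, primitivity would give an integral class $u\in H^2(Y)$ with $u|_D=S$. Then $S\cdot F=u\cdot F\cdot D$ would be divisible by $m$. But $S\cdot F=-1$.
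\end{proof}

For a class $v$ of square $-2$, let $\rho_v(x)=x+(x\cdot v)v$ be the reflection in $v$. The Dehn twist in a Lagrangian sphere $S$ is a symplectomorphism inducing $\rho_S$; see \cite{Se}. We use the following theorem of Ebeling (\cite{E1}, \cite[\S5.3]{E2}; see also \cite{Be}).

\medskip

\noindent\emph{Let $L$ be a nondegenerate even lattice generated by a set $\Delta$ of vectors of square $-2$. Suppose that $\Delta$ is a single orbit of the group $\Gamma$ generated by the $\rho_v$, $v\in\Delta$, and that $\Delta$ contains the vanishing cycles of the singularity $U_{12}: x^3+y^3+z^4=0$. Then $\Gamma$ has finite index in $O(L)$, and}
\begin{equation}\label{roots}
\Delta=\{v\in L:\ v^2=-2,\ v\cdot L=\ZZ\}.
\end{equation}

\begin{prop}\label{monodromy}
There is a sublattice $L$ of finite index in $V_\ZZ\cap h^\perp$, containing $V_\ZZ\cap\cN^\perp$, with the following properties. The set $\Delta$ in \emph{(\ref{roots})} generates $L$ and consists of classes of Lagrangian spheres. The group $\Gamma$ generated by the reflections in $\Delta$ has finite index in $O(L)$ and is induced by symplectomorphisms of $D$.
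\end{prop}

\begin{proof}
Let $\Delta_0$ be the set of vanishing cycles of the linear system $|D|$. They are represented by Lagrangian spheres. By Lefschetz theory \cite{La}, they generate the nondegenerate lattice
$$\Lambda=V_\ZZ\cap\cN^\perp=\ker\big(H_2(D)\to H_2(Y)\big)$$
and form a single orbit under their reflections. For large $d$ the linear system separates jets of any fixed order. So it contains a divisor with a $U_{12}$ singularity, together with a versal deformation of that singularity. Hence Ebeling's theorem applies to $(\Lambda,\Delta_0)$.

Let $S$ be any Lagrangian sphere in $D$. By Lemma \ref{planes}, $\Lambda\cap S^\perp$ contains a hyperbolic plane. A vector of square $-2$ in this plane lies in $\Delta_0$ by (\ref{roots}), and is fixed by $\rho_S$. Hence $\rho_S\Delta_0$ meets $\Delta_0$.

Let $\Gamma$ be generated by the reflections in all the sets $\rho_S\Delta_0$; these sets include $\Delta_0$ itself. Each of them lies in one $\Gamma$-orbit and meets $\Delta_0$. So they all lie in a single orbit $\Delta$. The group $\Gamma$ is generated by Dehn twists, and $\Delta$ consists of classes of Lagrangian spheres. Let $L\subset h^\perp$ be the lattice generated by $\Delta$. By Ebeling's theorem it remains only to show that $L\otimes\QQ=h^\perp$.

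Let $S$ be a Lagrangian sphere whose class is not in $\cN$. Then $\delta\cdot S\neq0$ for some $\delta\in\Delta_0$, and the formula for $\rho_S\delta$ shows that $S\in L\otimes\QQ$. This applies to the sphere of Lemma \ref{antidiagonal}.

Now let $B$ vary as well. The space of smooth pairs $(B,D)$ maps onto the space of smooth surfaces $B$ by a submersion with connected fibers, so every loop of surfaces lifts. Parallel transport along the lifts gives symplectomorphisms of $D$ preserving $\cN$. Hence $L\otimes\QQ$ contains spheres mapping to $\ell'-[\CP^1]$ for every $\ell'$ in the monodromy orbit of $[\ell]$. The monodromy acts irreducibly on the primitive homology of $B$ \cite{La}, and $[\ell]$ is not a multiple of $H$. So these classes span the kernel of $[\omega]$ on $H_2(Y;\QQ)$. Since $L\supset\Lambda$, we conclude that $L\otimes\QQ=h^\perp$.
\end{proof}

By Borel's density theorem \cite{Bo}, the Zariski closure of $\Gamma$ contains $SO(h^\perp)$.

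\bigskip

We now bring in the algebra $A$. Identify $A^6$ with $\QQ$ so that $c^3=3d$, and write
$$A^2=\QQ c\oplus A',\qquad A'=\{x\in A^2:\ c^2x=0\}.$$
Since $n\geq2$, we can fix a non-zero $x_*\in A'$. The polynomials of degree at most two on the dual space $(A')^*$ form a vector space
$$\mathcal P=\QQ\oplus A'\oplus \mathrm{Sym}^2A'$$
of dimension $p=\binom{n+1}{2}$. For large $d$ we have $p\leq s$. Choose $t_1,\dots,t_q\in(A')^*$ such that
$$t_1(x_*)>t_2(x_*)>\cdots>t_q(x_*)>0,$$
and such that evaluation at $t_1,\dots,t_p$ is an isomorphism $\mathcal P\to\QQ^p$. The second condition holds generically.

Let $P\subset H^2(B;\QQ)$ be the primitive cohomology, regarded also as a subspace of $H^2(Y;\QQ)$. Denote its intersection form on $B$ by $\langle\ ,\ \rangle$. Both indices of inertia of $P$ tend to infinity with $d$, and hence so does its Witt index over $\QQ$. For $C\in V$ define $\bar C\in P$ by
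$$\langle u,\bar C\rangle=u\cdot C\quad\text{for all }u\in P .$$
The map $C\mapsto\bar C$ takes $h^\perp$ onto $P$ and vanishes on $\cN^\perp$.

\begin{lem}\label{classes}
There are symplectic spheres $C_1,\dots,C_s$ of area $1$ and Lagrangian spheres $C_{s+1},\dots,C_q$ in $D$ such that:
\begin{enumerate}
\item[(a)] their classes are linearly independent modulo $\cN$;
\item[(b)] $\nu=N-\sum C_i$ lies in $\Delta$;
\item[(c)] the classes $\bar C_i$, $i>s$, are all equal to one class $\bar\delta$, and the map
$$\Phi:\mathcal P\oplus\QQ\to P,\qquad \Phi(\varphi,a)=\sum_{j\leq s}\varphi(t_j)\bar C_j+a\bar\delta,$$
is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\delta\in\Delta$ with $\bar\delta\neq0$. For $j\leq s$ we take $C_j$ in the orbit $\Gamma e_j$, where $e_j$ is given by Lemma \ref{lines}. Every class in this orbit is represented by a symplectic sphere of area $1$. Since $e_j^2<0$, the orbit is Zariski dense in the irreducible quadric
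$$\{v:\ h\cdot v=1,\ v^2=e_j^2\},$$
whose affine span is the hyperplane $h\cdot v=1$. We can therefore choose $C_j$ outside any finite collection of proper affine subspaces of that hyperplane.

Let $\varphi_1,\dots,\varphi_p$ be the basis of $\mathcal P$ dual to $t_1,\dots,t_p$. Then
$$\Phi(\varphi_i,0)=\bar C_i+\sum_{p<j\leq s}\varphi_i(t_j)\bar C_j .$$
Choose $C_s,C_{s-1},\dots,C_1$ in this order. Require each to lie outside the span of $\cN$ and the classes already chosen. For $i\leq p$ require also that $\Phi(\varphi_i,0)$ lie outside the span of $\bar\delta$ and the $\Phi(\varphi_j,0)$ with $j>i$. For large $d$ each requirement excludes a proper affine subspace. Thus $\Phi$ is injective.

A reflection in $\Delta$ changes an integral class by an element of $L$. Hence
$$\nu_0=N-\sum_{j\leq s}C_j=\sum_{j\leq s}(e_j-C_j)\in L .$$
By Lemma \ref{planes} there are $4d^4$ mutually orthogonal hyperbolic planes which are orthogonal to $\cN$, $\delta$ and $C_1,\dots,C_s$. They lie in $L$. Denote their standard isotropic bases by $\xi_0,\zeta_0;\ \xi_1,\zeta_1;\ \dots$. Let $w_1,\dots,w_k$ be the first $k$ terms of the sequence
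$$\xi_1+\xi_0,\quad \zeta_1+y\zeta_0,\quad \xi_2,\quad \zeta_2,\quad \xi_3,\quad\zeta_3,\ \dots$$
where the integer $y$ is still to be chosen. There are enough terms because $k=6d^4+O(d^3)$.

Put $C_{s+i}=\delta+w_i$. This class has square $-2$ and pairs to $1$ with one of the basis vectors. So it lies in $\Delta$, and is the class of a Lagrangian sphere. Also $\bar C_{s+i}=\bar\delta$, which completes (c). The $w_i$ are linearly independent, and the sum of the hyperbolic planes is nondegenerate and orthogonal to $\cN,\delta,C_1,\dots,C_s$. This gives (a).

Finally, $\nu=\nu_0-k\delta-\sum w_i$ lies in $L$, and
$$\nu\cdot\zeta_0=-1,\qquad \nu^2=(\nu_0-k\delta)^2+2\lfloor k/2\rfloor+2y .$$
As $L$ is even, we can choose $y$ so that $\nu^2=-2$. Then $\nu\in\Delta$.
\end{proof}

These spheres determine $\hat H$ and $\hat\cN$. We next find the cubic form of $A$ inside $\hat H$.

\begin{lem}\label{subspace}
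There is a linear map $u:A'\to P$ such that the linear map $A^2\to\hat H$ defined by
$$c\mapsto[\omega],\qquad x\mapsto\hat x=u(x)-\sum_i t_i(x)E_i\quad(x\in A')$$
has the following properties.
\begin{enumerate}
\item[(a)] It preserves the cubic forms.
\item[(b)] It is injective, and its image $W$ restricts to a nondegenerate subspace of $V$ orthogonal to $\nu$.
\item[(c)] The class $w=\hat x_*$ satisfies \emph{(\ref{area})} for all $i>s$.
\end{enumerate}
\end{lem}

\begin{proof}
To a linear map $u$ associate the following five forms on $A'$:
$$\lambda(x)=\langle u(x),\bar\delta\rangle,\qquad Q(x)=\langle u(x),u(x)\rangle,$$
$$f_a(x)=\sum_{j\leq s}t_j(x)^a\langle u(x),\bar C_j\rangle\qquad(a=0,1,2).$$
They are homogeneous of degrees $1$, $2$ and $a+1$ respectively. We claim that they can be prescribed arbitrarily and independently.

We have $\lambda(x)=\langle u(x),\Phi(0,1)\rangle$ and $f_a(x)=\langle u(x),\Phi(x^a,0)\rangle$, where $x^a\in\mathrm{Sym}^aA'$. Since $\Phi$ is injective and $P$ is nondegenerate, every bilinear form on $A'\times(\mathcal P\oplus\QQ)$ is of the form $\langle u_0(\cdot),\Phi(\cdot)\rangle$. So some $u_0$ has the prescribed $\lambda,f_0,f_1,f_2$.

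The images of $\Phi$ and $u_0$ have dimensions bounded independently of $d$. For large $d$, their common orthogonal complement therefore contains a hyperbolic subspace of dimension $2(n-1)$. Every quadratic form on $A'$ is pulled back from this subspace by a linear map $u_1$. Replacing $u_0$ by $u_0+u_1$ changes $Q$ by that quadratic form and leaves the other four forms unchanged. This proves the claim.

A class $u\in P$ satisfies $u^3=0$ and $[\omega]\cdot u^2=\langle u,u\rangle$ on $Y$. Its product with any two classes in the span of $H$ and $F$ is zero. Recall also that $h\cdot C_i$ is $1$ for $i\leq s$ and $0$ for $i>s$. Writing $t_i$ for $t_i(x)$, we find from (\ref{cubic}) that $[\omega]^2\cdot\hat x=0$ and
\begin{align}
[\omega]\cdot\hat x^2&=Q(x)-\textstyle\sum_{j\leq s}t_j^2,\label{eq1}\\
\hat x^3&=-3f_2(x)-3\lambda(x)\textstyle\sum_{i>s}t_i^2+R(t).\label{eq2}
\end{align}
On $D$ we have $h\cdot\hat x|_D=-\sum_{j\leq s}t_j$ and
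\begin{align}
\hat x|_D\cdot\nu&=-f_0(x)-k\lambda(x)-\textstyle\sum_it_i\,C_i\cdot\nu,\label{eq3}\\
(\hat x|_D)^2&=MQ(x)-2f_1(x)-2\lambda(x)\textstyle\sum_{i>s}t_i+\big(\sum_it_iC_i\big)^2.\label{eq4}
\end{align}

We now choose the five forms in turn. For $i>s$, the left side of (\ref{area}) is $\lambda(x_*)$ plus a number independent of $u$. Choose $\lambda$ with $\lambda(x_*)$ so large that (c) holds.

Choose $Q$ so that (\ref{eq1}) equals $cx^2$, and $f_2$ so that (\ref{eq2}) equals $x^3$. Since $[\omega]^3=c^3$ and $c^2x=0$, this gives (a).

Choose $f_0$ so that (\ref{eq3}) vanishes. As $h\cdot\nu=0$, the restriction of $W$ is then orthogonal to $\nu$. Finally choose $f_1$ so that the quadratic form
$$(\hat x|_D)^2-(h\cdot\hat x|_D)^2/h^2$$
is nondegenerate on $A'$. Then the intersection form of $D$ pulls back to a nondegenerate form on $A^2$, and (b) follows.
\end{proof}

It remains to remove the rest of $\hat H$.

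\begin{lem}\label{twist}
There is a symplectomorphism $g$ of $D$ satisfying condition \emph{(a)} of Proposition \ref{double}.
\end{lem}

\begin{proof}
The subspace $W|_D\oplus\QQ\nu$ is nondegenerate, contains $h$, and lies in $\hat\cN$. Let $V'$ be its orthogonal complement, and put $\cN'=\hat\cN\cap V'$. By the definition of $k$,
$$2\dim\cN'=r-n-1-b\leq\dim V' .$$
By (\ref{size}) we have $\dim\cN'>b^+(D)$, so $\cN'$ is not totally isotropic.

We first find $\gamma\in SO(V'\otimes\CC)$ with $\cN'\cap\gamma\cN'=0$, working over $\CC$. Write $\cN'=I\oplus\cN''$, where $I$ is the radical and $\cN''\neq0$ is nondegenerate. There is an orthogonal decomposition $V'=(I\oplus I^*)\oplus V''$ with $I^*$ isotropic and dual to $I$, and with $\cN''\subset V''$. Here $\dim V''\geq2\dim\cN''$. By Witt's theorem, some isometry exchanges $I$ and $I^*$ and takes $\cN''$ into its orthogonal complement in $V''$. This isometry moves $\cN'$ off itself. Precomposing, if necessary, with the reflection in a non-isotropic vector of $\cN''$ makes its determinant $1$.

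Thus $\cN'\cap\gamma\cN'=0$ is a non-empty Zariski open condition on $SO(V')$. By Proposition \ref{monodromy}, the elements of $\Gamma$ which fix $W|_D\oplus\QQ\nu$ pointwise form an arithmetic subgroup of $O(V')$. The space $V'$ is indefinite and of large dimension, so Borel's density theorem shows that one of these elements, $\gamma$, satisfies the condition. Then
$$\hat\cN\cap\gamma\hat\cN=W|_D\oplus\QQ\nu .$$
The reflection $\rho_\nu\in\Gamma$ fixes $W|_D$, reverses $\nu$ and preserves $\hat\cN$. Take $g$ with $g^*=\gamma\rho_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result}]
Apply Proposition \ref{double} to the spheres of Lemma \ref{classes}, the subspace $W$ and class $w=\hat x_*$ of Lemma \ref{subspace}, and the map $g$ of Lemma \ref{twist}. The result is a closed simply connected symplectic 6-manifold $X$ with $H^2(X;\QQ)\cong A^2$, whose cubic form is twice that of $A$. Since $2\dim\hat H=r+n+1-b$, we have $b_3(X)=2b$. Hence $H^*(X;\QQ)\cong A$.

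The symplectic class is $c+\epsilon x_*$, with $\epsilon$ as small as we like. By (\ref{adjoint}) the canonical class is $(M-2)c$, and its cube on $X$ is $2\cdot3d\cdot(M-2)^3$.
\end{proof}

\section{Concluding remarks}

The choice $Y=B\times\CP^1$ is what makes an arbitrary cubic form possible. In (\ref{eq1}) the blow-ups contribute only negative squares. Starting from $\CP^3$, one could only reach cubic forms for which some quadratic form $x\mapsto cx^2$ has a single positive direction, as in the Hodge index theorem. The primitive cohomology of $B$ supplies the other positive directions. The price is the class $F$, which has square zero and is fixed by all algebraic monodromy. Lemma \ref{antidiagonal} is what removes it.

The construction needs $b_2\geq2$ because the blow-ups must have distinct sizes. The canonical class always survives in $X$ and assigns size zero to each of them, so a second class is required.

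Two refinements remain open here. Our manifolds have $c_1\neq0$, and we do not know which algebras occur among the symplectic Calabi--Yau 6-manifolds studied in \cite{BK,FP}. We have also made no attempt to control the integral cohomology ring or the Pontryagin class. Doing so would require an integral form of Lemma \ref{twist} and a more flexible supply of pairs $(Y,D)$. It would bring the method to bear on the existence of symplectic forms on a given smooth 6-manifold.

\end{document}
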